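# The optimal inequality between scalar curvature and bottom of the spectrum on manifolds without positive scalar curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $V$ be a closed manifold of dimension $n\ge5$. We prove that Davaux's inequality $\inf\operatorname{scal}(V,g)\le-\frac{4n}{n-1}\lambda_0(\tilde V,\tilde g)$ holds for every metric $g$ as soon as $V$ carries no metric of positive scalar curvature. This condition is also necessary. No spin structure and no assumption on the fundamental group are needed. Equality holds exactly for Ricci-flat and hyperbolic metrics. In dimension four we obtain the same conclusions when $V\times S^1$ has no metric of positive scalar curvature.

## 1. Introduction

Let $(V,g)$ be a closed connected Riemannian manifold of dimension $n$, and let $\lambda_0(\tilde V,\tilde g)$ be the bottom of the spectrum of the positive Laplacian on its universal covering. The obstructions of Lichnerowicz and of Gromov–Lawson give $\inf\operatorname{scal}\le0$. K. Ono [Ono] strengthened this conclusion to $\inf\operatorname{scal}\le-4\lambda_0$, and H. Davaux [Dav] found the optimal constant.

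**Theorem 1.1 (H. Davaux).** *If $V$ is spin with non-zero $\hat A$-genus, or is enlargeable by finite spin coverings, then*
$$\inf\operatorname{scal}(V,g)\le-\frac{4n}{n-1}\,\lambda_0(\tilde V,\tilde g).\tag{1.1}$$

The assumption has been weakened several times. O. Munteanu and Jiaping Wang [MW] treated dimension three. Jinmin Wang and B. Zhu [WZ1] proved (1.1) when $\tilde V$ is spin and its Dirac operator has non-zero higher index. This covers rationally essential manifolds with $\tilde V$ spin whose group satisfies the strong Novikov conjecture. Under assumptions of this kind, the equality case was settled by Wang–Zhu [WZ2] and by F. Bei and S. Cecchini [BC]. Further conditions on twisted Dirac operators appear in [BC] and [Liu].

Above dimension three, all these results need a spin covering and information on a Dirac operator. The only evident necessary condition for (1.1) to hold for all $g$ is that $V$ have no metric of positive scalar curvature. We show that it is sufficient.

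**Theorem 1.** *Let $V$ be a closed connected manifold of dimension $n\ge5$ which carries no metric of positive scalar curvature. Then every metric $g$ on $V$ satisfies (1.1).*

We call a metric *hyperbolic* if it has constant negative sectional curvature.

**Theorem 2.** *Under the same assumptions, equality holds in (1.1) if and only if $g$ is Ricci-flat or hyperbolic.*

Both theorems follow from an existence result. Put
$$\mathcal L_g=-\frac{4n}{n-1}\Delta+\operatorname{scal},\qquad\Delta=\operatorname{div}\nabla .$$

**Theorem 3.** *Let $(V,g)$ be closed and connected, of dimension $n\ge3$. Assume that $\mathcal L_g\ge0$ on $L^2(\tilde V)$ and that $g$ is neither Ricci-flat nor hyperbolic. Then there are a compact manifold $\mathcal W$ with $\partial\mathcal W=V\sqcup Z$ and a retraction $x:\mathcal W\to V$ such that $T\mathcal W$ is stably isomorphic to $x^*TV$ and $Z$ carries a metric of positive scalar curvature. If $n\ge5$, then $V$ itself carries such a metric.*

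The method builds on recent work. Graph deformations of scalar curvature go back to Schoen–Yau [SY2]. The OpenAI preprint [OAI] uses them to shorten many functions at a cost logarithmic in their number. Ma, Wang, Xie, Yu and Zhu [MWXYZ] give a weighted version. Both papers work over an auxiliary parameter space, an idea of Connes–Gromov–Moscovici [CGM]. Proposition 4.4 below is a version of their deformation theorem, which we prove in the form we need. A graph with tangent profile followed by a conformal change, as in Proposition 4.3, is used for another purpose by Z. Wang and J. Zhu [WaZ]. Torical bands, $\mu$-bubbles and the smoothing of mean convex boundaries are due to Gromov [Gr1, Gr2].

The new points are the treatment of the constant $4n/(n-1)$ and of the equality case without spinors, and the construction of a *closed* manifold of positive scalar curvature from non-invariant data on $\tilde V$.

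## 2. Outline of the proofs

We write $M=\tilde V$ and $\Gamma=\pi_1(V)$, and we keep the letter $g$ for the lifted metric. For a metric $g$ and a function $f$, put
$$S(g,f)=\operatorname{scal}_g+2\Delta f-|df|^2,\qquad\operatorname{div}_fX=\operatorname{div}X-X(f).$$
The usual conformal formulas give
$$e^{2\omega}S\big(e^{2\omega}g,\,f+(n-1)\omega\big)=S(g,f)-2\langle d\omega,df\rangle-(n-1)|d\omega|^2.\tag{2.1}$$

Consider a complete manifold of bounded geometry, with all derivatives of the curvature bounded. A metric on it is *tame* if it is uniformly equivalent to the given one and has bounded derivatives of all orders. A function is *tame* if its derivatives of all positive orders are bounded. A family is *tame* if these bounds are uniform and it depends continuously on the parameter in $C^\infty_{\rm loc}$. A construction is *natural* if it commutes with isometries and preserves tame families.

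The proof of Theorem 3 has four steps.

1. **We turn the spectral hypothesis into a pointwise one.** We obtain an equivariant family of pairs on $M$ with $S(g,f)+\frac1n|df|^2\ge\varepsilon$. The individual pairs are not $\Gamma$-invariant.
2. **We stretch the metrics.** One stretching removes the term $\frac1n|df|^2$. Further ones produce slowly varying substitutes for distance functions.
3. **We fold.** A one-parameter family of wide bands with $S\ge\varepsilon$ can be folded into a closed manifold of positive scalar curvature.
4. **We produce such a family.** A fixed point equation represents the bordism class of $V$ in a family with many parameters. A rapid winding eliminates all parameters but one.

These steps occupy Sections 3 to 6. Theorems 1 and 2 are deduced in Section 7, and Section 8 contains further consequences.

## 3. Use of the spectral hypothesis

Fix $o\in M$ and let $\mathcal O=\Gamma o$. Let $\mathcal P$ be the space of finitely supported probability measures on $\mathcal O$. Continuity on $\mathcal P$ means continuity on each simplex. For a function $u$ on $M$ and $\mu\in\mathcal P$, put $u_\mu=\sum_\gamma\mu(\gamma o)\,u\circ\gamma^{-1}$.

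**Proposition 3.1.** *Under the assumptions of Theorem 3, there are $\varepsilon>0$ and a $\Gamma$-equivariant tame family $(g_\mu,f_\mu)_{\mu\in\mathcal P}$ on $M$ such that*
$$S(g_\mu,f_\mu)+\tfrac1n|df_\mu|_{g_\mu}^2\ge\varepsilon.\tag{3.1}$$

For a positive solution $u$ of $\mathcal L_gu=0$ on $M$, put $\omega=\frac2{n-1}\log u$ and
$$E(u)=\operatorname{Ric}-(n-1)(\nabla^2\omega-d\omega\otimes d\omega)-\big(\Delta\omega+(n-1)|d\omega|^2\big)g .$$

**Lemma 3.2.** *If $E(u)=0$, then $g$ is Ricci-flat or hyperbolic.*

*Proof.* Put $q=|d\omega|^2$. The equation for $u$ reads $\operatorname{scal}=2n\Delta\omega+n(n-1)q$. Hence $0=\operatorname{tr}E(u)=\Delta\omega+(n-1)q$, and $\operatorname{scal}=-n(n-1)q$. In particular $q$ is $\Gamma$-invariant and attains its maximum.

With $T=\nabla^2\omega-d\omega\otimes d\omega+qg$, Bochner's formula becomes
$$\tfrac12\Delta q=|T|^2-\tfrac{n-3}2\langle d\omega,dq\rangle .$$
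By the strong maximum principle $q$ is constant, so $T=0$.

If $q=0$, then $\operatorname{Ric}=0$. If $q=a^2>0$, then $t=\omega/a$ satisfies $|dt|=1$ and $\nabla^2t=-a(g-dt^2)$. Thus $M=\mathbb R\times N$ with $g=dt^2+e^{-2at}g_N$. The curvature of $g$ is bounded, so $g_N$ is flat and $g$ is hyperbolic. ∎

*Proof of Proposition 3.1.* (a) We first find an equivariant tame family $g_\mu$ with $\mathcal L_{g_\mu}\ge2\varepsilon>0$. If the bottom of the spectrum of $\mathcal L_g$ is positive, take $g_\mu=g$.

Otherwise the bottom is $0$, and $\mathcal L_gu=0$ has positive solutions. By the Harnack and Schauder estimates their logarithms are uniformly tame, and those with $u(o)=1$ form a compact set in $C^\infty_{\rm loc}$. By Lemma 3.2 there is therefore a compact connected smooth domain $U$, whose translates cover $M$, such that $\int_U|E(u)|^2$ has a positive lower bound independent of $u$. Apply the Poincaré and Harnack inequalities on each translate of $U$ and sum. This gives $c>0$ such that
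$$\int\big(|d\psi|^2+|E(u)|^2\psi^2\big)u^2\ge c\int\psi^2u^2\tag{3.2}$$
for all positive solutions $u$ and all $\psi\in C_c^\infty(M)$.

For a variation $v$ of the metric,
$$\dot{\operatorname{scal}}=-\Delta\operatorname{tr}v+\operatorname{div}\operatorname{div}v-\langle\operatorname{Ric},v\rangle,\qquad\dot\Delta u=-\langle v,\nabla^2u\rangle-\langle\operatorname{div}v-\tfrac12d\operatorname{tr}v,du\rangle .$$
Moving the derivatives off $v$ gives $u\dot{\mathcal L}u=-\langle E(u),v\rangle u^2+\operatorname{div}(u^2Y)$, where $|Y|\le C(|v|+|\nabla v|)$. So for $g_t=g-tE(u)$ we have, uniformly in $u$,
$$u^{-1}\mathcal L_{g_t}u=t|E(u)|^2+t\,u^{-2}\operatorname{div}(u^2Y)+O(t^2).$$
The quadratic form of $\mathcal L_{g_t}$ at $u\psi$ is
$$\int\Big(\tfrac{4n}{n-1}|d\psi|_{g_t}^2+\psi^2u^{-1}\mathcal L_{g_t}u\Big)u^2\,d\mathrm{vol}_{g_t}.$$
Integrate the divergence by parts and use Cauchy–Schwarz, then (3.2). For small $t>0$ the form is at least
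$$\int\big(|d\psi|^2+t|E(u)|^2\psi^2-Ct^2\psi^2\big)u^2\ge(ct-Ct^2)\int\psi^2u^2 .$$
Now fix one solution $u$ and a small $t$, and take $g_\mu=g-tE(u_\mu)$.

(b) Let $\varphi=e^{-C\varrho}$, where $\varrho$ is a tame smoothing of the distance to $o$ and $C$ is so large that $\varphi\in L^2$. Put
$$w_\mu=(\mathcal L_{g_\mu}-\varepsilon)^{-1}\varphi_\mu>0 .$$
We have $|\nabla^j\varphi_\mu|\le C_j\varphi_\mu$, and comparison on small balls gives $\varphi_\mu\le Cw_\mu$. By the Harnack and Schauder estimates, $\log w_\mu$ is uniformly tame. It is continuous in $\mu$, because any local limit is an $H^1$ solution of the limiting equation, and that solution is unique.

For $f_\mu=-\frac{2n}{n-1}\log w_\mu$, the left side of (3.1) equals $w_\mu^{-1}\mathcal L_{g_\mu}w_\mu\ge\varepsilon$. ∎

## 4. Stretching the metric

### 4.1. The curvature formula

A *profile* is a smooth function $W$ of $\tau^2$, for $\tau\ge0$, such that
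$$W(0)=1,\qquad \frac{dW}{d(\tau^2)}>0,\qquad\tau\frac{dW}{d\tau}\le W .$$
Given $(g,f)$ and a function $h$, put
$$\tau=|dh|,\quad e=\nabla h/\tau,\quad c=1/W,\quad s=\sqrt{1-c^2},\quad X=se,\quad P=\operatorname{div}_fX .$$
The *stretched pair* is
$$g'=g+(W^2-1)\,e^\flat\otimes e^\flat,\qquad f'=f+\log W .$$
The objects $X$, $g'$ and $f'$ are smooth, also where $dh=0$. Moreover
$$g'^{-1}=g^{-1}-X\otimes X,\qquad|dh|_{g'}=\tau/W,\qquad e^{-f'}d\mathrm{vol}_{g'}=e^{-f}d\mathrm{vol}_g.\tag{4.1}$$

**Lemma 4.1.** *Let $\mathrm{II}$ be the second fundamental form of the level sets of $h$ in $g$. Where $dh\ne0$,*
$$S(g',f')\ge S(g,f)+s^2|\mathrm{II}|^2+e(s)^2+|d\log W|_{g'}^2+P^2+2X(P).$$

*Proof.* Let $\Sigma$ be a level set and $H=\operatorname{div}_fe$. The Gauss equation and the variation formula for mean curvature give
$$S(g,f)=S(g|_\Sigma,f+\log\tau)-|d^\Sigma\log\tau|^2-|\mathrm{II}|^2-2e(H)-H^2 .$$
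Stretching leaves $g|_\Sigma$ and $f+\log\tau$ unchanged. It multiplies $\tau$, $e$ and $|\mathrm{II}|$ by $c$, and it replaces $H$ by $H'=cH+e(c)$. Since $P=sH+e(s)$ and $s^2+c^2=1$,
$$2e(H)+H^2-2c\,e(H')-H'^2=2s\,e(P)+P^2+e(s)^2+e(c)^2 .$$
Here $e(c)^2$ is the normal part of $|d\log W|^2_{g'}$. For the tangential part, put $q=d\log W/d\log\tau\in[0,1]$. Then
$$|d^\Sigma\log\tau|^2-|d^\Sigma\log(c\tau)|^2=(2q-q^2)|d^\Sigma\log\tau|^2\ge|d^\Sigma\log W|^2.\qquad∎$$

The final estimates that we draw from this lemma compare continuous functions. They are immediate in the interior of $\{dh=0\}$, where $(g',f')=(g,f)$. We therefore check them only where $dh\neq0$.

### 4.2. The equation

**Lemma 4.2.** *Let $Q(t,\tau)$ be a smooth function of $(t,\tau^2)$ for $|t|<D$. Assume that $Q(0,\cdot)=0$, that $Q_t\ge c_0>0$, and that $|Q|\to\infty$ uniformly in $\tau$ as $|t|\to D$. Given a profile and tame $g,f,\rho$, there is a unique tame $h$ with $\sup|h-\rho|<D$ and*
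$$\operatorname{div}_fX=Q(h-\rho,\tau).$$
*It depends naturally on $(g,f,\rho)$, and*
$$\tau\le\sup|d\rho|+c_0^{-1}\sup|\operatorname{Ric}+\nabla^2f|.\tag{4.2}$$

*Proof.* Write $X=a(\tau^2)\nabla h$. The principal coefficients $A^{ij}=ag^{ij}+2a'h^ih^j$ have the positive eigenvalues $s/\tau$ and $ds/d\tau$.

We use the continuity method, replacing $\rho$ by $\lambda\rho$ for $0\le\lambda\le1$. The unknown is $t=h-\lambda\rho$, in the space of functions with bounded $C^{2,\alpha}$ norm. For $\lambda=0$, the function $t=0$ is a solution. The linearization is uniformly elliptic with zeroth order coefficient at most $-c_0$, so it is invertible. It remains to prove a priori estimates. We use Omori's principle: a bounded smooth function approaches its supremum along a sequence where its gradient tends to $0$ and its Hessian is at most $o(1)$.

Along such a sequence for $t$, the left side of the equation is bounded above in terms of the data. The same argument applies to $-t$, so $|t|\le D'<D$.

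Next differentiate the equation along $\nabla h$. With $q=\tau^2/2$ we get
$$A^{ij}q_{ij}\ge a\,(\operatorname{Ric}+\nabla^2f)(\nabla h,\nabla h)+Q_t\,\tau(\tau-|d\rho|)-O(|dq|).$$
Since $a\tau^2=s\tau\le\tau$, Omori's principle for $q$ gives (4.2).

The equation is now uniformly elliptic. The interior $C^{1,\alpha}$ and Schauder estimates [GT, Chapters 13 and 6] bound all derivatives, which proves existence.

The difference of two solutions satisfies a linear equation with zeroth order coefficient at most $-c_0$, so it vanishes. Uniqueness and the uniform estimates imply naturality. ∎

### 4.3. The optimal constant

**Proposition 4.3.** *Let $(g,f)$ be tame, with $S(g,f)+\frac1n|df|^2\ge\varepsilon>0$ and $|df|\le\Lambda$. There is a natural tame pair $(g_1,f_1)$ with*
$$g_1\ge\varepsilon_1g,\qquad S(g_1,f_1)\ge\varepsilon_1,$$
*where $\varepsilon_1\in(0,1)$ depends only on $n,\varepsilon,\Lambda$.*

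*Proof.* Let $0<\sigma<1$ and $L>0$. Apply Lemma 4.2 with
$$\rho=f,\qquad W=\sqrt{1+L^2\tau^2},\qquad Q=\tan\frac{\sigma t}{2\Lambda}.$$
Then $|dh|_{g'}=c\tau\le1/L$, and $\omega=(h-f)/n$ satisfies $|\omega|\le\pi\Lambda/(n\sigma)$. Put $g_1=e^{2\omega}g'$ and $f_1=f'+(n-1)\omega$.

Let $\xi=d\log W-d\omega$. In the metric $g'$ we have the identity
$$|d\log W|^2-2\langle d\omega,df'\rangle-(n-1)|d\omega|^2=|\xi|^2+\tfrac1n\big(|df|^2-|dh|^2\big).$$
Put $y=X(f)$, so that $|df|^2_{g'}=|df|_g^2-y^2$. By (2.1) and Lemma 4.1,
$$e^{2\omega}S(g_1,f_1)\ge\varepsilon-\frac{y^2}n-\frac1{L^2}+\Big[s^2|\mathrm{II}|^2+P^2+\xi(ce)^2\Big]+2X(P).\tag{4.3}$$

The level sets have dimension $n-1$, and $s\operatorname{tr}\mathrm{II}=P+y-e(s)$. By Cauchy–Schwarz,
$$s^2|\mathrm{II}|^2+P^2\ge\frac{(y-e(s))^2}n\ge\frac{y^2}n-\frac{2y\,e(s)}n .$$
On the other hand $\xi(ce)=\xi_0-c\tau/n$, where
$$\xi_0=\frac{s\,e(s)}c+\frac{c\,e(f)}n,\qquad\text{so that}\qquad\xi_0^2\ge\frac{2y\,e(s)}n .$$
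The two cross terms cancel. Since $\xi(ce)^2\ge(1-\sigma)\xi_0^2-1/(\sigma L^2)$, the bracket in (4.3) is at least
$$\sigma P^2+(1-\sigma)\frac{y^2}n-\frac1{\sigma L^2}.$$
Finally $2X(P)=2Q_t(s\tau-y)\ge-2\Lambda Q_t=-\sigma(1+P^2)$. Hence
$$e^{2\omega}S(g_1,f_1)\ge\varepsilon-\sigma(1+\Lambda^2)-\frac2{\sigma L^2}.$$
Choose $\sigma$ small, then $L$ large. ∎

### 4.4. Shortening many functions

The scheme of the next proof, with successive passes and a telescoping trace, is that of [OAI]; see also [MWXYZ, §4].

**Proposition 4.4.** *Let $(g,f)$ be tame with $S(g,f)\ge\varepsilon$, where $0<\varepsilon<1$. Let $\rho_1,\dots,\rho_m$ be tame with $|d\rho_i|\le\Lambda$. For every $\delta>0$ there are natural tame $g_*,f_*,h_1,\dots,h_m$ such that*
$$S(g_*,f_*)\ge\varepsilon/2,\qquad|dh_i|_{g_*}\le\delta,\qquad|h_i-\rho_i|\le C(n,\varepsilon)\,\Lambda\sqrt{1+\log m}.$$

*Proof.* (a) *One function.* Fix $\kappa,\eta\in(0,1)$. Let $G$ be the solution of
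$$G'=\eta+\tfrac14(\kappa tG+G^2),\qquad G(0)=0 .$$
It is odd. For $t\ge1$ we have $G\ge\eta e^{\kappa(t^2-1)/8}$ and $G'\ge G^2/4$. So $G$ blows up at a time
$$D\le5+\sqrt{8\kappa^{-1}\log(1/\eta)}.$$

Take the profile $W=(1+\tau^2+(2\tau)^{2l})^{1/(2l)}$, with the integer $l$ so large that $\kappa s^2\le\eta$ for $\tau\le1/2$. Note that $\tau/W\le1/2$. Take
$$Q=t\sqrt{\kappa^2s^2+(G/t)^2},$$
regarded as a function of $(t,s)$. For $t>0$ we have $Q\ge\max(\kappa ts,G)$, $\;G'\ge G/t\ge\eta$ and $QQ_t=\kappa^2ts^2+GG'$. It follows, for all $t$, that
$$Q_t\ge\eta,\qquad Q^2-s^2Q_s^2\ge G^2,\qquad2sQ_t\le2\kappa s^2+2\eta+G^2 .$$

Suppose that $g\ge g_0$ and $|d\rho|_{g_0}\le1$, so that $e(\rho)\le|e|_{g_0}\le1$. Let $h$ be given by Lemma 4.2. Then $|h-\rho|<D$ and $|dh|_{g'}\le1/2$. We have
$$e(P)=Q_s\,e(s)+Q_t(\tau-e(\rho)),\qquad e(s)^2+2sQ_s\,e(s)\ge-s^2Q_s^2 .$$
Lemma 4.1 therefore gives
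$$S(g',f')-S(g,f)\ge G^2-(2\kappa s^2+2\eta+G^2)\,(e(\rho)-\tau)_+ .$$
A loss occurs only where $e(\rho)>\tau$, and it is at most $2\kappa s^2+2\eta$. At such a point, either $\tau\le1/2$ and $\kappa s^2\le\eta$, or $|e|_{g_0}>1/2$ and $s^2\le4|X|_{g_0}^2$. Hence
$$S(g',f')\ge S(g,f)-8\kappa|X|^2_{g_0}-4\eta.\tag{4.4}$$

(b) *One pass.* Apply (a) successively to $m$ functions which are $1$-Lipschitz for the initial metric $g_0$. The metrics increase, so all the new functions are $\frac12$-Lipschitz at the end. By (4.1), $\sum_iX_i\otimes X_i\le g_0^{-1}$, and so $\sum_i|X_i|^2_{g_0}\le n$. By (4.4), the total loss is at most $8n\kappa+4m\eta$.

(c) *Iteration.* In pass $j=0,1,\dots$, divide the current functions by $2^{-j}\Lambda$, apply (b) with
$$\kappa_j=\frac{2^{-j}\varepsilon}{64n},\qquad\eta_j=\frac{2^{-j}\varepsilon}{32m},$$
and multiply back. Stop when $2^{-j}\Lambda\le\delta$. The losses sum to at most $\varepsilon/2$. Each function moves by at most
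$$\Lambda\sum_j2^{-j}\Big(5+\sqrt{8\kappa_j^{-1}\log(1/\eta_j)}\Big)\le C(n,\varepsilon)\Lambda\sqrt{1+\log m}.\qquad∎$$

## 5. Folding a family of bands

**Proposition 5.1.** *Let $\varepsilon>0$, $D=2\pi\sqrt{2/\varepsilon}$ and $\ell=12D$. Let $Y^{n+1}$ be a manifold with a submersion $\zeta:Y\to\mathbb R$ and a proper smooth function $\rho:Y\to(-\ell-1,\ell+1)$. Suppose that the fibres $N_\zeta$ carry pairs $(g,f)$, smooth on $Y$, with*
$$S(g,f)\ge\varepsilon,\qquad|d\rho|_g\le1 .$$
*Then there is a smooth domain containing $\{\rho\le-\ell\}$ and contained in $\{\rho<\ell\}$ whose boundary $Z$ carries a metric of positive scalar curvature.*

We shall fold along mean convex hypersurfaces. These can be smoothed in every dimension, by the following lemma of Gromov [Gr1]. We include a proof.

**Lemma 5.2.** *Let $\Omega$ have compact boundary and locally minimize $\operatorname{area}(\partial\Omega)-\int_\Omega\varphi$, where $\varphi>0$ is smooth. Then there is a smooth strictly mean convex domain which differs from $\Omega$ only in a prescribed neighbourhood of $\partial\Omega$.*

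*Proof.* Let $r$ be the distance to $\partial\Omega$ inside $\Omega$, and let $\mathcal C=\{r_0\le r\le3r_0\}$ with $r_0$ small. Let $z\in\mathcal C$, and let $y\in\partial\Omega$ be a nearest point. A tangent cone at $y$ lies in a half-space. So $y$ is a regular point, where the mean curvature is $\varphi(y)$ (see [Mag] for the regularity theory).

Bend a small piece of $\partial\Omega$ strictly outwards around $y$, keeping its tangent plane at $y$ and keeping its mean curvature above $\varphi(y)/2$. Then $z$ is not a focal point of this piece. Minus the normal distance to the piece is smooth near $z$ and is at most $-r$, with equality at $z$. By the Riccati inequality its level sets are strictly mean convex near $z$, provided $r_0$ is small in terms of $\min\varphi$ and the Ricci curvature.

Subtract $\operatorname{dist}(\cdot,z)^4$, add a small constant, and use the compactness of $\mathcal C$. We obtain finitely many functions $\phi_i$ on closed balls $U_i$, without critical points and with strictly mean convex level sets, such that
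$$\phi_i<-r\ \text{ near }\partial U_i,\qquad-r<\max_i\phi_i<-r+r_0/4\ \text{ on }\mathcal C .$$
Choose cut-off functions $\chi_i$ supported in the interior of $U_i$ and equal to $1$ near $\{\phi_i\ge-r\}$. Put
$$\phi=A^{-1}\log\sum_i\chi_ie^{A\phi_i},\qquad\pi_i=\chi_ie^{A(\phi_i-\phi)} .$$
The terms containing derivatives of the $\chi_i$ are exponentially small as $A\to\infty$. So at a regular point of $\phi$, on the hyperplane $\Pi=\ker d\phi$,
$$\operatorname{tr}_\Pi\nabla^2\phi=\sum_i\pi_i\Big(\operatorname{tr}_\Pi\nabla^2\phi_i+A\,\big|d\phi_i|_\Pi\big|^2\Big)+o(1).$$
We have $\operatorname{tr}_\Pi\nabla^2\phi_i\ge c-C\big|d\phi_i|_\Pi\big|$ with $c>0$. The trace is therefore positive for large $A$. A regular level of $\phi$ near $-2r_0$ bounds the required domain. ∎

*Proof of Proposition 5.1.* Below, $C$ denotes constants independent of $\zeta$ and of a large parameter $L$.

(a) *A last stretching.* Choose a smooth $\chi:[-\ell,\ell]\to[0,1]$ which equals $1$ on $[-11D,11D]$ and vanishes exactly at $\pm\ell$. The function $\chi(\rho)$ has bounded derivatives. Hence the metrics $\chi(\rho)^{-2}g$ on $N_\zeta\cap\{|\rho|<\ell\}$ are complete, of uniformly bounded geometry, and $f,\rho$ are uniformly tame for them. Apply Lemma 4.2 to these metrics with
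$$W=\sqrt{1+L^2\tau^2},\qquad Q=\alpha\tan(\alpha t/4),\qquad\alpha=\sqrt{\varepsilon/2}.$$
By uniqueness and the uniform estimates, $h$ and its derivatives along the fibres are continuous in $\zeta$.

From now on we work in $\{|\rho|\le11D\}$. There $|h-\rho|<D$ and $|dh|_{g'}\le1/L$, and (4.2) gives $W\le CL$. Since $2X(P)\ge-2Q_t=-\varepsilon/4-P^2/2$, Lemma 4.1 gives
$$S(g',f')\ge\tfrac34\varepsilon+\tfrac12P^2+|d\log W|^2_{g'}.$$
By (4.1), the weighted Laplacian of $h$ for $(g',f')$ is $L^{-1}\operatorname{div}_f(X/W)$. Its absolute value is at most $L^{-1}(|P|+|d\log W|_{g'})$.

Fix a smooth function $\psi$ with $\psi(t)=0$ for $|t|\le4D$ and $\psi(t)=1$ for $|t|\ge5D$. Put $f''=f'-\sqrt L\,\psi(h)$. For large $L$,
$$S(g',f'')\ge S(g',f')-CL^{-1/2}\big(1+|P|+|d\log W|_{g'}\big)\ge\varepsilon/2 .$$
By (2.1), the metric $\bar g=e^{-2f''/(n-1)}g'$ has positive scalar curvature. For a hypersurface with $g$-unit conormal $\nu$,
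$$d\operatorname{area}_{\bar g}=e^{\sqrt L\psi(h)}\,|\nu|_{g'}\,e^{-f}\,d\operatorname{area}_g,\qquad\frac1{CL}\le|\nu|_{g'}\le1.\tag{5.1}$$

(b) *Mean convex domains.* We claim that, for large $L$, each fibre contains smooth domains $\Omega^\pm_\zeta$, strictly mean convex for $\bar g$, with
$$\{\pm\rho\le D\}\subset\Omega_\zeta^\pm\subset\{\pm\rho<8D\}.$$
By symmetry it suffices to treat the sign $+$.

Choose regular values $\rho_1\in(D,2D)$ and $\rho_2\in(2D,3D)$ of $\rho$ on the fibre. By the coarea formula we may assume that $\operatorname{area}_g\{\rho=\rho_2\}\le C$. Choose a smooth $\varphi>0$ which exceeds the $\bar g$-mean curvature of the levels of $\rho$ near $\{\rho=\rho_1\}$ and satisfies $\varphi\,d\mathrm{vol}_{\bar g}\le d\mathrm{vol}_g$ on $\{\rho\ge\rho_2\}$. Fix $r_1\le D/3$ so small that $g$-balls of radius $3r_1$ are uniformly close to Euclidean balls. Let $O$ be the $r_1$-neighbourhood of $\{\rho\ge8D\}$ for $g$.

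Let $\Omega$ minimize
$$\operatorname{area}_{\bar g}(\partial\Omega)-\int_{\Omega\cap\{\rho>\rho_1\}}\varphi\,d\mathrm{vol}_{\bar g}$$
among sets of finite perimeter which contain $\{\rho\le\rho_1\}$ and avoid $O$. By the choice of $\varphi$ and the usual barrier comparison, $\Omega$ contains a neighbourhood of $\{\rho\le\rho_1\}$. We show that it also stays away from $O$.

Comparison with $\{\rho\le\rho_2\}$ gives $\operatorname{area}_{\bar g}(\partial\Omega)\le C$. By (5.1),
$$\operatorname{area}_g\big(\partial\Omega\cap\{\rho\ge6D\}\big)\le CLe^{-\sqrt L}.$$
Let $\rho(y)=8D$ and $v(r)=\mathrm{vol}_g(\Omega\cap B_g(y,r))$. Since $v(r_1)=0$, the relative isoperimetric inequality gives
$$v(3r_1)^{1-1/n}\le CLe^{-\sqrt L}.\tag{5.2}$$
Compare $\Omega$ with $\Omega\setminus B_g(y,r)$, and use (5.1) and the isoperimetric inequality. For almost every $r\le3r_1$,
$$v^{1-1/n}\le CL(v'+v).$$
By (5.2) the last term can be absorbed, so $(v^{1/n})'\ge1/(CL)$ wherever $v>0$. If $v(2r_1)>0$, then $v(3r_1)^{1/n}\ge r_1/(CL)$, which contradicts (5.2) for large $L$.

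Thus $\partial\Omega$ touches neither obstacle, and Lemma 5.2 proves the claim. We now fix $L$.

(c) *Folding.* Identify nearby fibres over $\{|\rho|\le10D\}$ by the flow of a lift of $\partial_\zeta$. Let $(\zeta_j)_{j\in\mathbb Z}$ be an arithmetic progression with small step. Put $\Omega_j=\Omega^+_{\zeta_j}$ for even $j$ and $\Omega_j=\Omega^-_{\zeta_j}$ for odd $j$.

Transport $\Omega_j$ and $\Omega_{j+1}$ to the fibre over the midpoint of $[\zeta_j,\zeta_{j+1}]$, and let $Z_j$ be their intersection. It is a compact manifold with boundary $\partial\Omega_j\sqcup\partial\Omega_{j+1}$. By properness of $\rho$, it is empty for large $|j|$.

On $Z_j$, interpolate between $\bar g_{\zeta_j}$ near $\partial\Omega_j$ and $\bar g_{\zeta_{j+1}}$ near $\partial\Omega_{j+1}$. Use a fixed cut-off function of $\rho$ which varies only in $\{|\rho|\le D/2\}$. If the step is small, the two metrics are uniformly $C^2$-close, so the result has positive scalar curvature.

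The pieces $Z_{j-1}$ and $Z_j$ are isometric near $\partial\Omega_j$, and this boundary is strictly mean convex in both. Gluing along such boundaries preserves the existence of positive scalar curvature ([GL1, §5], [BH]). Hence the closed manifold $Z=\bigcup_jZ_j$ carries such a metric.

To embed $Z$ in $Y$, join $Z_{j-1}$ to $Z_j$ by the cylinder over $\partial\Omega_j$ and round the corners. This hypersurface bounds the domain whose slices near $\zeta_j$ are $\Omega_j$ for even $j$ and the complement of $\Omega_j$ for odd $j$. ∎

## 6. Proof of Theorem 3

By Propositions 3.1 and 4.3, we have an equivariant tame family, again denoted by $(g_\mu,f_\mu)_{\mu\in\mathcal P}$, with
$$g_\mu\ge\varepsilon_1g,\qquad S(g_\mu,f_\mu)\ge\varepsilon_1.\tag{6.1}$$
Distances in $M$ refer to $g$.

### 6.1. Slowly varying maps to a complex

For $r\ge1$, let $m_0$ be the number of points of $\mathcal O$ at distance at most $2r$ from $o$. Then $m_0\le e^{Cr}$. The following complex is designed to allow torsion in $\Gamma$.

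For a finite subgroup $H\subset\Gamma$ and $z\in\mathcal O$, let $T(H,z)$ be the set of points of $Hz$ that can be reached from $z$, within $Hz$, by steps of length at most $2r$. It is the orbit of $z$ under the group generated by
$$\{\gamma\in H:\operatorname{dist}(z,\gamma z)\le2r\}.$$
For fixed $z$, this generating set is a non-empty subset of a fixed set with $m_0$ elements. Also $T(H,z')=T(H,z)$ for $z'\in T(H,z)$. Two facts follow.

* Only finitely many of the sets $T(H,z)$ contain a given point.
* If $z$ is fixed and $H$ runs through a chain of subgroups, at most $m_0$ different sets occur.

Let $K_0$ be the simplicial complex whose vertices are the sets $T(H,z)$. Its simplices are the collections of at most $m_0^2$ vertices which all meet one ball $B(x,r)$. It is locally finite, and $\Gamma$ acts on it cocompactly with finite stabilizers. Replacing each vertex by the uniform measure on it defines an equivariant map $\mu:K_0\to\mathcal P$.

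Let $K$ be the second barycentric subdivision of $K_0$. A vertex $v$ of $K$ is a simplex of the first subdivision; call the number of vertices of that simplex the *type* of $v$. The vertices of a simplex of $K$ have different types, so they lie in different orbits. Their stabilizers $\Gamma_v$ form a chain.

Let $k$ be the number of orbits of vertices of $K$. For $y\in K$, let $\bar y\in\mathbb R^k$ list the barycentric coordinates of $y$ by orbit. Put $\eta=1/(2m_0^2)$. Every point of $K$ has a barycentric coordinate which is at least $2\eta$.

**Lemma 6.1.** *If $r$ is large enough, then for every $\delta>0$ there are an equivariant tame family $(g_p,f_p)_{p\in K}$ and maps $\Phi_p^\lambda:M\to K$, continuous in $(x,p,\lambda)\in M\times K\times[0,1]$ and jointly equivariant in $(x,p)$, such that:*

1. *$S(g_p,f_p)\ge\varepsilon_1/2$;*
2. *$x\mapsto\overline{\Phi^0_p(x)}$ is $\delta$-Lipschitz for $g_p$;*
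3. *$\Phi^1_p$ does not depend on $p$.*

*Proof.* Let $v$ be a vertex of $K$. Each $\Gamma_v$-orbit in $\mathcal O$ lies within $2r$ of fewer than $m_0$ others. So we can partition $\mathcal O$ into $\Gamma_v$-invariant sets $\mathcal O_{v,j}$, $1\le j\le m_0$, such that two points of $\mathcal O_{v,j}$ at distance at most $2r$ lie in the same $\Gamma_v$-orbit. We choose these partitions equivariantly in $v$.

Smooth the function $\min(r,\operatorname{dist}(\cdot,\mathcal O_{v,j}))$ with a fixed $\Gamma$-invariant kernel. This gives uniformly tame functions $\rho_{v,j}$, with error at most $1$ and $|d\rho_{v,j}|_g\le2$.

For $p\in K$, let $v_i$ be the vertex of type $i$ in its support and $p_i$ the corresponding coordinate. Put $p_i=0$ if there is no such vertex. Apply Proposition 4.4 to $(g_{\mu(p)},f_{\mu(p)})$ and to the $m_0^3$ functions
$$\min(1,p_i/\eta)\,\rho_{v_i,j},$$
ordered lexicographically in $(i,j)$. We obtain $(g_p,f_p)$ satisfying (1), and functions $h_{ij}$ with arbitrarily small differentials. By naturality they are continuous and equivariant in $p$.

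By (6.1), the functions move by at most $D=C\sqrt r$, where $C$ is independent of $r$ and $\delta$. **We fix $r$ so that $r\ge2D+4+\operatorname{diam}V$.**

Define $\Phi^0_p(x)$ by normalizing the measure
$$\sum_{i,j}(p_i-\eta)_+\,\big(r-D-2-h_{ij}(x)\big)_+\;\big[T(\Gamma_{v_i},z)\big],\qquad z\in\mathcal O_{v_i,j}\cap B(x,r).$$
If a coefficient is non-zero, then $\operatorname{dist}(x,\mathcal O_{v_i,j})<r-1$. So $z$ exists, and $T(\Gamma_{v_i},z)$ does not depend on its choice. The total mass is at least $\eta$: take $i$ with $p_i\ge2\eta$, and $j$ with $\operatorname{dist}(x,\mathcal O_{v_i,j})\le\operatorname{diam}V$.

Define $\Phi^1(x)$ by normalizing $\sum_{z\in\mathcal O}(r-\operatorname{dist}(x,z))_+[\{z\}]$.

The ball $B(x,r)$ contains at most $m_0$ points of $\mathcal O$. The groups $\Gamma_{v_i}$, together with the trivial group, form a chain. So at most $m_0^2$ vertices occur in $\Phi_p^0(x)$ and $\Phi^1(x)$ together, and the two points lie in a common simplex of $K_0$. Let $\Phi^\lambda_p$ be the linear interpolation between them.

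Finally, $y\mapsto\bar y$ is Lipschitz and $K$ is now fixed. So (2) holds when the differentials of the $h_{ij}$ are small enough. ∎

### 6.2. The fixed point equation

Let $y\in K$ and $b\in\mathbb R^k$ satisfy $|b-\bar y|_\infty<\eta$. Let $\sigma(y,b)\in K$ be the normalization of the non-zero measure
$$\sum_{v\in\operatorname{supp}y}(b_{\Gamma v}-\eta)_+\,[v].$$
Near any such pair $(y_0,b_0)$ we have
$$\sigma(y,b)=\sigma(y_0,b).\tag{6.2}$$
Indeed, an orbit on which $b_0<\eta$ does not contribute near $b_0$. An orbit on which $b_0\ge\eta$ has a vertex in $\operatorname{supp}y_0$, and for $y$ near $y_0$ this is its only vertex in $\operatorname{supp}y$.

Define
$$\mathcal E=\Big\{(x,p,b,\lambda):\ \big|b-\overline{\Phi_p^\lambda(x)}\big|_\infty<\eta,\ \ p=\sigma\big(\Phi_p^\lambda(x),b\big)\Big\}\Big/\Gamma,\qquad F=b-\overline{\Phi^\lambda_p(x)},$$
and let $\mathcal E_\lambda$ be the slice at $\lambda$. These objects have the following properties.

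* By (6.2), the equation for $p$ reads locally $p=\sigma(y_0,b)$. So $(x,b,\lambda):\mathcal E\to V\times\mathbb R^k\times[0,1]$ is a local homeomorphism. It makes the Hausdorff space $\mathcal E$ a smooth manifold with $T\mathcal E=x^*TV\oplus\mathbb R^{k+1}$.
* The map $F:\mathcal E\to(-\eta,\eta)^k$ is proper. Indeed, modulo $\Gamma$ we may keep $x$ in a compact set. Then $\Phi^\lambda_p(x)$, and hence $p$, stay in a finite subcomplex.
* The slice $\mathcal E_1$ is an open subset of $V\times\mathbb R^k$, on which $F=b-\overline{\Phi^1(x)}$. The zero set of $F$ there is a graph over $V$.
* Along the fibres of $b:\mathcal E_0\to\mathbb R^k$, the point $p$ is locally constant. So these fibres inherit the pairs $(g_p,f_p)$, and $F$ is $\delta$-Lipschitz along them.

Replace $F$ by a smooth map within $\eta/4$ of it. We can arrange that on $\mathcal E_1$ it is still $b$ minus a function of $x$, and that its differential along the fibres of $\mathcal E_0$ has norm at most $2\delta$. The set $\{|F|_\infty\le\eta/4\}$ is compact. Near its intersection with $\mathcal E_0$ we mollify the pairs in the variable $b$, keeping $S\ge\varepsilon_1/3$.

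### 6.3. Reduction to one parameter

Let $\ell$ be the constant of Proposition 5.1 for $\varepsilon=\varepsilon_1/4$. The torus $T^{k-1}=\mathbb R^{k-1}/\mathbb Z^{k-1}$ embeds as a hypersurface of $\mathbb R^k$, so we can fix an embedding
$$\iota:T^{k-1}\times[-\ell-1,\ell+1]\to(-\eta/4,\eta/4)^k .$$
It does not depend on $\delta$. On the preimage of its image in $\mathcal E_0$, write $F=\iota(\theta,\rho)$. **We fix $\delta$ so small that $|d\rho|\le1/2$ along the fibres.**

Write $b=(b',\zeta)\in\mathbb R^{k-1}\times\mathbb R$. For a large number $J$, put
$$Y=\big\{\theta=Jb'\bmod\mathbb Z^{k-1},\ \ |\rho|<\ell+1\big\}\subset\mathcal E_0 .$$
All derivatives of $\theta$ are bounded independently of $J$. By the implicit function theorem, $Y$ is locally a graph $b'=\beta(x,\zeta)$, and the derivatives of $\beta$ of each positive order are $O(1/J)$. Thus $(x,\zeta):Y\to V\times\mathbb R$ is a local diffeomorphism. Also $\rho:Y\to(-\ell-1,\ell+1)$ is proper.

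In the coordinate $x$, give each fibre of $\zeta$ the pair obtained by substituting $b'=\beta(x,\zeta)$ in the pairs on $\mathcal E_0$. Its $2$-jet differs by $O(1/J)$ from the $2$-jet at frozen $b$. So for large $J$ we have $S\ge\varepsilon_1/4$ and $|d\rho|\le1$ on these fibres. Proposition 5.1 now gives a closed hypersurface $Z\subset Y$ which carries positive scalar curvature.

### 6.4. The bordism

Let $\rho_0\in(\ell,\ell+1)$ be a regular value of $\rho|_Y$, with level set $Z'$. Let $\mathcal W_1\subset Y$ be the compact region between $Z$ and $Z'$. Its normal bundle in $\mathcal E_0$ is framed by $d(\theta-Jb')$.

Consider the map
$$F-(1-\lambda)\,\iota(Jb',\rho_0):\mathcal E\to\mathbb R^k .$$
Its zero set is compact. It vanishes transversally along $Z'$ in $\mathcal E_0$, and along a graph over $V$ in $\mathcal E_1$. After a small perturbation in the interior, its zero set is a framed bordism $\mathcal W_0\subset\mathcal E$ from $Z'$ to $V$.

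The two resulting framings of $Z'$ differ by the matrix $d\iota(\theta,\rho)$, which is defined and invertible on all of $\mathcal W_1$. Hence the tangent bundle of $\mathcal W=\mathcal W_0\cup\mathcal W_1$ is stably isomorphic to $x^*TV$. The map $x$ is the identity on $V$. This proves the first assertion of Theorem 3.

Now let $n\ge5$. Since $\dim\mathcal W\ge6$ and $T\mathcal W$ is stably pulled back by $x$, interior surgeries make $x:\mathcal W\to V$ $3$-connected [Wa1, Theorem 1.2]. The pair $(\mathcal W,V)$ is then $2$-connected. So $\mathcal W$ is built on $V$ with handles of index at least $3$ [Wa2]. Equivalently, $V$ is obtained from $Z$ by surgeries of codimension at least $3$. Such surgeries preserve the existence of positive scalar curvature [GL2, SY1]. ∎

## 7. Proof of Theorem 1 and Theorem 2

Suppose that
$$\inf\operatorname{scal}(V,g)\ge-\frac{4n}{n-1}\lambda_0(\tilde V,\tilde g).$$
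Then $\mathcal L_g\ge0$ on $\tilde V$. Since $V$ has no metric of positive scalar curvature, Theorem 3 shows that $g$ is Ricci-flat or hyperbolic.

Conversely, both kinds of metric give equality in (1.1). If $g$ is Ricci-flat, then $\tilde V$ has polynomial volume growth and both sides vanish. If $g$ has curvature $-1$, then $\operatorname{scal}=-n(n-1)$ and $\lambda_0=(n-1)^2/4$. This proves both theorems. ∎

## 8. Generalizations and remarks

### 8.1. Other dimensions and explicit conditions

Recall that a closed oriented manifold is *rationally essential* if its fundamental class has non-zero image in $H_n(B\Gamma;\mathbb Q)$. Its *higher $\hat A$-genera* are the numbers $\langle\hat A(V)\cup c,[V]\rangle$, where $c$ is pulled back from $H^*(B\Gamma;\mathbb Q)$.

**Corollary 8.1.** *Let $V$ be closed and connected, of dimension $n\ge3$. The conclusions of Theorems 1 and 2 hold in each of the following cases:*

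*(a) $V\times T^j$ has no metric of positive scalar curvature, for some $j$ with $n+j\ge5$;*

*(b) $V$ is oriented and rationally essential;*

*(c) $V$ is oriented, $\tilde V$ is spin, and some higher $\hat A$-genus of $V$ is non-zero.*

*In particular (1.1) holds on every closed aspherical manifold of dimension at least three, with equality exactly for flat and hyperbolic metrics.*

*Proof.* For (a), multiply the bordism of Theorem 3 by $T^j$ before performing the surgeries. Conditions (b) and (c) pass to $V\times T^2$. They exclude positive scalar curvature by [OAI, Theorem 1.1] and [MWXYZ, Theorem 1.1] respectively. For an aspherical manifold, apply (b) to an oriented finite covering. A Ricci-flat metric is then flat by the Cheeger–Gromoll theorem. ∎

This is the only place where we rely on results of the preprints [OAI] and [MWXYZ]. Case (b) removes both the spin and the Novikov assumptions from the theorems of [WZ1, WZ2] on rationally essential manifolds.

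### 8.2. Optimality

By Theorem 3, a closed manifold of dimension $n\ge5$ carries positive scalar curvature if and only if $\mathcal L_g$ has positive bottom of spectrum on $\tilde V$ for some metric $g$ on $V$. Hyperbolic manifolds show that this fails for every coefficient larger than $\frac{4n}{n-1}$. For the operator on $V$ itself, the threshold is the larger conformal constant $\frac{4(n-1)}{n-2}$; see [AFH].

### 8.3. Dimension four

For orientable three-manifolds, Theorems 1 and 2 are known [BC]. In dimension four, Corollary 8.1 leaves open the manifolds $V$ which have no metric of positive scalar curvature although $V\times S^1$ has one. Such examples come from Seiberg–Witten theory. Our argument determines $Z$ only up to bordism, and we do not know whether (1.1) holds for all of them.
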